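# Symplectic ball packings of coadjoint orbits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Caviedes Castro bounded the size of a symplectic ball in a coadjoint orbit of a compact Lie group. We show that his bound and the volume are the only obstructions to embedding any number of balls of any sizes, unless the orbit is $\mathbb P^n$, a quadric, or $\mathbb P^1\times\mathbb P^{n-1}$. No rationality or regularity is assumed. This determines all packing numbers of the non-exceptional orbits and settles the remaining cases of the Karshon–Tolman conjecture. The embeddings come from a general packing theorem for projective manifolds.

## 1. Introduction

Let $E(a_1,\dots,a_n)=\{\sum\pi|x_i|^2/a_i\le1\}\subset\mathbb C^n$ and $B(a)=E(a,\dots,a)$. An *embedding* of a compact set means a symplectic embedding of a neighbourhood of it.

Let $G$ be a compact connected Lie group, and let $\mathcal O_\lambda$ be the coadjoint orbit through a dominant $\lambda$, of complex dimension $n\ge1$. Normalize its Kostant–Kirillov–Souriau form $\omega_\lambda$ as in [CC]. Put
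$$
w(\lambda)=\min_\beta\,\langle\lambda,\check\beta\rangle,\qquad 
v(\lambda)=\int_{\mathcal O_\lambda}\omega_\lambda^n=n!\prod_\beta\frac{\langle\lambda,\check\beta\rangle}{\langle\rho,\check\beta\rangle}.
$$
Here $\beta$ runs over the positive roots with $\langle\lambda,\check\beta\rangle\neq0$, and $\rho$ is half the sum of all positive roots.

### Previous results

Extending work of Karshon–Tolman [KT], Lu and Zoghi, Caviedes Castro [CC] proved
$$\operatorname{Gwidth}(\mathcal O_\lambda,\omega_\lambda)\le w(\lambda)\tag{1}$$
for simple $G$. Bonala and Cupit-Foutou [BC, Theorem 1.1] proved more generally that the Gromov width of a projective Kähler manifold is at most the area of any minimal rational curve. This applies to any covering family of lines, so (1) holds for all $G$.

The Karshon–Tolman conjecture asserts equality in (1). It is known in types A, B, D by Pabiniak [Pa], for rational orbits by Fang–Littelmann–Pabiniak [FLP], and for regular orbits by Alekseev–Hoffman–Lane–Li [AHLL]. Hoffman and Lane [HL] reduced the remaining cases to an algebraic conjecture.

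For several balls, the orbits of real dimension four are understood through the work of McDuff–Polterovich [MP] and Biran [Bi]. In higher dimensions the following are known.

- A projective manifold of degree $d$ has a full packing by exactly $d$ equal balls (Kaveh [Ka]). Witt Nyström [WN] fills it by an ellipsoid.
- A closed rational symplectic manifold has full packings by $k$ equal balls for all sufficiently large $k$ (Buse–Hind [BH]).

Siegel and Yao [SY] conjectured the complete answer when the target is a ball; see Corollary D and the attribution below it.

### New results

**Theorem A.** *Suppose $\mathcal O_\lambda$ is not biholomorphic to $\mathbb P^n$, a quadric $Q^n$, or $\mathbb P^1\times\mathbb P^{n-1}$. Then $B(a_1)\sqcup\dots\sqcup B(a_k)$ embeds in $(\mathcal O_\lambda,\omega_\lambda)$ if and only if*
$$\max_i a_i<w(\lambda)\qquad\text{and}\qquad\sum_i a_i^n<v(\lambda).$$
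*More generally, for $a_i\le b_i$, the union $\bigsqcup_iE(a_i,\dots,a_i,b_i)$ embeds if and only if $\max a_i<w(\lambda)$ and $\sum a_i^{n-1}b_i<v(\lambda)$.*

**Corollary B.**

1. *Every coadjoint orbit of positive dimension of every compact connected Lie group has Gromov width $w(\lambda)$.*
2. *For the orbits in Theorem A, the supremal fraction of the volume that can be filled by $k$ equal balls is $\min\{1,\,k\,w(\lambda)^n/v(\lambda)\}$.*

For example, $\mathrm{Gr}(3,\mathbb C^6)$ has a full packing by $k$ equal balls exactly when $k\ge42$. A regular $U(3)$-orbit with eigenvalue gaps $a\le b$ has one exactly when $k\ge 3b(a+b)/a^2$.

To state the general theorem, put $m=n-1$ and define $\mu:\mathbb C^m\to\mathbb R^m_+=[0,\infty)^m$ by $\mu(x)=(\pi|x_1|^2,\dots,\pi|x_m|^2)$. Write $|p|=\sum p_i$. A *profile* is a nonzero continuous convex function $h:\mathbb R^m_+\to[0,\infty)$ with compact support. It defines a compact star-shaped set
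$$Z(h)=\{(x,\zeta)\in\mathbb C^m\times\mathbb C:\ \mu(x)\in\operatorname{supp}h,\ \pi|\zeta|^2\le h(\mu(x))\}$$
of volume $\int h$. The profile $b\,(1-|p|/a)_+$ gives $E(a,\dots,a,b)$.

**Theorem C.** *Let $X$ be a connected projective manifold of dimension $n\ge2$, with a Kähler form $\omega$ whose class lies in $\mathrm{NS}(X)\otimes\mathbb R$. Let $L$ be a very ample line bundle of positive sectional genus, that is, $(K_X+(n-1)L)\cdot L^{n-1}\ge0$. Let $w>0$ be such that $[\omega]-w\,c_1(L)$ is pseudoeffective.*

*If $h_1,\dots,h_k$ are profiles supported in $\{|p|<w\}$ and $\sum\int h_i<\int_X\omega^n/n!$, then $\bigsqcup Z(h_i)$ embeds in $(X,\omega)$. The image can be chosen to avoid any given smooth, possibly disconnected, complex hypersurface $Y$.*

In particular, for every real ample class, rational or not, sufficiently small balls are obstructed only by volume. Together with [BC], Theorem C also solves the packing problem for every smooth $X\subset\mathbb P^N$ of positive sectional genus that is covered by lines. If lines have area $1$, the conditions are $\max a_i<1$ and $\sum a_i^n<\deg X$. This includes all smooth hypersurfaces of degree $3\le d\le n$ in $\mathbb P^{n+1}$.

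Theorem C also handles the first exceptional family.

**Corollary D.** *For $n\ge3$, the union $\bigsqcup B(a_i)$ embeds in the interior of $B(1)$, or equivalently in $\mathbb P^n$ with lines of area $1$, if and only if $\sum a_i^n<1$ and $a_i+a_j<1$ for all $i\ne j$.*

**Attribution.** Corollary D is the Siegel–Yao conjecture. I recall a 2026 OpenAI manuscript announcing its proof by a comparison lemma for toric Hamiltonians, packing over a surface with a handle, and algebraic degeneration. Sections 2 and 3 follow that strategy as I remember it. I could not consult the manuscript or verify the reference, so everything needed is proved here. I claim no priority for that strategy or for Corollary D.

The new results are Theorem A, Corollary B and Theorem C. Their main additional ingredient is Section 4, which produces the required handle in an arbitrary projective manifold and real class. It uses a rescaling of sections as in [Ka, WN], and differentiation in a parameter as in [EKL].

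## 2. A comparison lemma

Call $\Delta$ *admissible* if
$$\Delta=\{p\in\mathbb R^m_+:b_\nu\cdot p\le1\text{ for all }\nu\}$$
for a finite nonempty family of vectors $b_\nu$ with strictly positive entries. Put
$$\Delta^\circ=\{p\in\mathbb R_+^m:b_\nu\cdot p<1\ \forall\nu\},\quad \partial_+\Delta=\Delta\setminus\Delta^\circ,\quad V=\mu^{-1}(\Delta),\quad V^\circ=\mu^{-1}(\Delta^\circ).$$
We regard functions on $\Delta$ as functions on $V$ through $\mu$. The standard form on $\mathbb C^m$ is $\omega_0=\sum dp_i\wedge d\theta_i$, with $\theta_i\in\mathbb R/\mathbb Z$. Let $\mathcal C$ be the set of continuous concave functions on $\Delta$. It is complete in the supremum norm.

Fix $i$ and write $p=(u,q)$, where $u=p_i$. Then $\Delta=\{q\ge0,\ 0\le u\le b(q)\}$ for a continuous concave function $b$ on $\mathbb R^{m-1}$. For $F\in\mathcal C$ define
$$R_iF(u,q)=\max_{0\le s\le b(q)-u}\ \min\{F(s,q),F(s+u,q)\}.\tag{2}$$
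This function is continuous. It is concave, being a partial maximum of a jointly concave function on a convex set.

We have $R_iF(u,q)\ge c$ exactly when $\{F(\cdot,q)\ge c\}$ contains an interval of length $u$. So $R_iF(\cdot,q)$ is the decreasing rearrangement of $F(\cdot,q)$. Consequently $R=R_m\cdots R_1:\mathcal C\to\mathcal C$ satisfies
$$\|RF-RF'\|\le\|F-F'\|,\quad \int RF=\int F,\quad\min RF=\min F,\quad RF(0)=\max F.\tag{3}$$

**Lemma 1.** *For $F\in\mathcal C$ and $\varepsilon>0$ there is $\psi\in\operatorname{Ham}_c(V^\circ)$ with $F\circ\psi> RF-\varepsilon$ on $V$.*

*Proof.* By composition, it suffices to treat one $R_i$, say $R_1$, and to obtain an error of at most $2\varepsilon$. Since $R_1$ is nonexpanding, we may assume that $F$ is strictly concave.

*A planar construction.* Let $D$ be the open disc of area $1$. On the slit disc use the coordinates $(u,\theta)\in(0,1)^2$, where $u=\pi|\zeta|^2$. Given $N$, take small numbers $\eta_1>\dots>\eta_N>0$ and set
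$$Q_j=[\eta_j,\,j/N-\eta_j]\times[\eta_j,\,1-\eta_j].$$
Then $Q_j$ has area greater than $(j-1)/N$, and $Q_j+(\sigma,0)\subset\operatorname{int}Q_{j+1}$ for $0\le\sigma\le1/N$.

Two strictly nested chains of smooth closed discs in $D$ with the same areas differ by an element of $\operatorname{Ham}_c(D)$, by isotopy extension and Moser's theorem. Hence there is $\psi_0\in\operatorname{Ham}_c(D)$ with
$$\psi_0(\{u\le(j-1)/N\})\subset Q_j\qquad(1\le j\le N).\tag{4}$$
Let $T_j^\sigma$ be a Hamiltonian flow supported in $Q_{j+1}$ that translates $Q_j$ by $(\sigma,0)$ for $0\le\sigma\le1/N$. For $\sigma_1,\dots,\sigma_{N-1}\in[0,1/N]$ put
$$\Psi_\sigma=T_{N-1}^{\sigma_{N-1}}\circ\dots\circ T_1^{\sigma_1}\circ\psi_0 .$$
The factors with index below $j$ preserve $Q_j$, and the others translate it in succession. Therefore
$$\Psi_\sigma(\{u\le (j-1)/N\})\subset\Big\{0\le u-\sum_{l\ge j}\sigma_l\le j/N\Big\}.\tag{5}$$
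The map $\Psi_\sigma$ is generated by a time-dependent Hamiltonian $\Lambda_t(\zeta;\sigma)$ that is smooth in all variables and supported in a fixed compact subset of $D$.

*Adding parameters.* Choose $\delta>0$ so that $F$ and $R_1F$ vary by less than $\varepsilon$ on segments of length $3\delta$. Choose $N$ with $2b(q)/N<\delta$ on $\Delta$, and a smooth function $\tilde b$ with $b-\delta<\tilde b<b$.

For $q\ge0$ with $b(q)\ge\delta$, write the superlevel set of $F(\cdot,q)$ of length $jb(q)/N$ as $b(q)I_j(q)$, where
$$I_j(q)=[s_j(q),\,s_j(q)+j/N].$$
By strict concavity this interval exists and gives the unique maximizer in (2). So $s_j$ is continuous. The intervals are nested, so $s_N=0$ and $s_j-s_{j+1}\in[0,1/N]$. Choose smooth $\sigma_j(q)\in[0,1/N]$ with $|\sum_{l\ge j}\sigma_l-s_j|\le1/N$ for all $j$.

Let $\chi(q)$ be a smooth cutoff equal to $1$ on $\{b\ge3\delta\}$ and supported in $\{b>2\delta\}$. Let $\psi$ be the time-one map of
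$$\chi(q)\,\tilde b(q)\,\Lambda_t\big(x_1/\tilde b(q)^{1/2};\sigma(q)\big),\qquad q=(\pi|x_2|^2,\dots,\pi|x_m|^2).$$
This Hamiltonian has compact support in $V^\circ$, and its flow preserves $q$. Where $\chi=1$, the map $\psi$ acts on $x_1$ by $\Psi_{\sigma(q)}$, rescaled to the disc of area $\tilde b(q)$.

Let $\mu(x)=(u,q)$ and $\mu(\psi x)=(u',q)$. If $u\ge b(q)-3\delta$, then
$$F(u',q)\ge\min F(\cdot,q)=R_1F(b(q),q)>R_1F(u,q)-\varepsilon.$$
Otherwise $\chi(q)=1$ and $u/\tilde b\le1-1/N$. Take the least $j$ with $u/\tilde b\le(j-1)/N$. Then $|u-jb/N|\le2\delta$, and by (5), $u'$ lies within $2\delta$ of $bI_j$. Hence
$$F(u',q)>R_1F(jb/N,q)-\varepsilon>R_1F(u,q)-2\varepsilon.\qquad\square$$

**Lemma 2.** *Let $H\in\mathcal C$ satisfy $\int_\Delta H>0$ and $H>0$ on $\partial_+\Delta$. Then there are $K\in\mathcal C$ and $\psi\in\operatorname{Ham}_c(V^\circ)$ with*
$$(K+H)\circ\psi>K\quad\text{on }V.$$

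*Proof.* Let $\bar H>0$ be the mean of $H$. Choose $\eta\in(0,1)$ with $H>0$ outside $(1-\eta)\Delta$. Then choose $\kappa\in(0,1)$ with $2\kappa\|H\|<\eta\bar H$.

By (3), the map $U\mapsto R((1-\kappa)U+\kappa H)$ is a contraction of $\mathcal C$. Let $U$ be its fixed point and put $W=(1-\kappa)U+\kappa H$, so that $U=RW$. From (3) we get $\|U\|\le\|H\|$, and both $U$ and $W$ have mean $\bar H$. Moreover
$$U(0)=\max W\ge\bar H,\qquad c:=\min U=\min W.$$

Suppose $c\le0$. On $(1-\eta)\Delta$, concavity gives $U\ge\eta U(0)+(1-\eta)c\ge c+\eta\bar H$, and so $W\ge U-2\kappa\|H\|>c$. Outside $(1-\eta)\Delta$ we have $W>(1-\kappa)c\ge c$. This contradicts $\min W=c$. Hence $c>0$.

Lemma 1 now gives $\psi$ with $W\circ\psi>U-\kappa c$. Since $U+\kappa H=W+\kappa U\ge W+\kappa c$, the function $K=U/\kappa$ works. $\square$

## 3. Packing over a surface with a handle

Let $\Sigma$ be a compact connected oriented surface with boundary. A *connection* is a smooth family $A=(A_x)_{x\in V}$ of 1-forms on $\Sigma$, regarded as a 1-form on $\Sigma\times V$. Put $\Omega_A=\omega_0+dA$. If $A=f\,ds+g\,dt$ in oriented coordinates, then
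$$\Omega_A^{\,n}=n\big(\partial_sg-\partial_tf+dg(X_f)\big)\,ds\wedge dt\wedge\omega_0^m,\qquad\text{where }\iota_{X_f}\omega_0=d_xf.\tag{6}$$
Call $A$ *positive* if the expression in parentheses is positive. In that case $\Omega_A$ is symplectic.

Call $A$ *toric* if $A_x$ depends only on $\mu(x)$. Then $dg(X_f)=0$, so positivity means that every $dA_x$ is a positive area form on $\Sigma$. Positive toric connections therefore form a convex set.

**Proposition 3.** *Let $\Sigma$ have positive genus, and let $A$ be a positive toric connection. Let $h_1,\dots,h_k$ be profiles supported in $\Delta^\circ$, and let $H$ be as in Lemma 2. If*
$$\int_\Sigma dA_x>H(x)+\sum_ih_i(x)\qquad\text{for all }x\in V,$$
*then $\bigsqcup Z(h_i)$ embeds in $(\operatorname{int}\Sigma\times V^\circ,\Omega_A)$.*

*Proof.* Choose an annulus $N=[0,1]\times\mathbb R/\mathbb Z\subset\operatorname{int}\Sigma$, with oriented coordinates $(s,t)$, such that $\Sigma'=\Sigma\setminus\operatorname{int}N$ is connected. This is the only use of the genus.

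**Step 1: extension.** Let $a$ be a positive toric connection defined near $\partial N$, with $\int_{\partial N}a_x<\int_\Sigma dA_x$ for all $x$. We claim that there is a positive toric connection over $\Sigma'$ equal to $a$ near $\partial N$ and to $A$ near $\partial\Sigma$.

Take any toric connection $e$ with these boundary germs. By Stokes' theorem, $\int_{\Sigma'}de_x>0$. Let $0\le\chi\le1$ equal $1$ near $\partial\Sigma'$ and be supported in a thin collar. Fix a positive area form $\upsilon$, and define $r(x)$ by requiring that
$$\chi\,de_x+r(x)(1-\chi)\upsilon$$
have the same integral as $de_x$. If the collar is thin enough, then $r>0$ and this form is positive.

Its difference from $de_x$ has integral zero and compact support in the connected surface $\operatorname{int}\Sigma'$. The compactly supported Poincaré lemma gives a primitive by a fixed linear operator, so the primitive is smooth in $x$ and toric. Adding it to $e_x$ proves the claim.

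**Step 2: a new connection.** Take $K$ and $\psi$ from Lemma 2. Approximate $h_i$, $K-\sum h_i$ and $K+H$ uniformly by smooth functions $\tilde h_i>h_i$, $g_-$ and $g_+$ of $p$, so that
$$g_+\circ\psi>g_-+\sum_i\tilde h_i,\qquad g_+(x)-g_-(x)<\int_\Sigma dA_x.\tag{7}$$

Let $\psi_s$ be an isotopy from the identity to $\psi$, generated by a Hamiltonian $f(s,x)$ with compact support in $(0,1)\times V^\circ$. Let $\varrho:[0,1]\to[0,1]$ be smooth and nondecreasing, equal to $0$ near $0$ and to $1$ near $1$. Choose $c>0$ smaller than the minima of $g_+\circ\psi-g_-$ and of $\int_\Sigma dA_x$. Put
$$\hat g(s,x)=g_-(x)+cs+\varrho(s)\big(g_+(\psi x)-g_-(x)-c\big),\qquad g(s,x)=\hat g(s,\psi_s^{-1}x).$$
Then $\partial_s\hat g>0$, which says that $f\,ds+g\,dt$ is positive. This connection equals $(g_-+cs)\,dt$ near $s=0$ and $(g_++c(s-1))\,dt$ near $s=1$.

By Step 1 and (7), the connections
$$A^1=cs\,dt,\qquad A^2=f\,ds+cs\,dt,\qquad A^3=f\,ds+g\,dt$$
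over $N$ have positive toric extensions over $\Sigma'$ that equal $A$ near $\partial\Sigma$. Use the same extension for $A^1$ and $A^2$.

**Step 3: Moser's argument.** The piecewise linear path $A\to A^1\to A^2\to A^3$ consists of positive connections. On the first segment, and over $\Sigma'$ throughout, this follows from convexity for toric connections. Over $N$, the expression in (6) equals $c$ along the second segment. Along the third segment it is affine in the path parameter, because $f$ is fixed, and it is positive at both ends.

Let $\xi$ be the Moser vector field of this path, defined by $\iota_\xi\Omega=-\dot A$. It vanishes near $\partial\Sigma\times V$. For some $r<1$, all connections in the path are toric outside $\mu^{-1}(r\Delta)$. There $\iota_{\partial_{\theta_i}}\Omega=-dp_i$, and hence
$$dp_i(\xi)=-\dot A(\partial_{\theta_i})=0.$$
So the flow exists on $\operatorname{int}\Sigma\times V^\circ$ along the whole path. Thus $\Omega_A$ and $\Omega_{A^3}$ are symplectomorphic there.

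**Step 4: the embedding.** The map $(s,t,x)\mapsto(s,t,\psi_sx)$ pulls $\Omega_{A^3}$ back to $\omega_0+d\hat g\wedge dt$. Using $y=\hat g$ as a coordinate identifies $\operatorname{int}N\times V^\circ$ with
$$\{(y,t,x):g_-(x)<y<g_+(\psi x)\},\qquad\text{with the form }\omega_0+dy\wedge dt.$$
By (7), this region contains the disjoint slabs $\{y_i<y<y_i+\tilde h_i,\ 0<t<1\}$, where $y_i=g_-+\sum_{j<i}\tilde h_j$.

Let $\phi_i^t$ be the Hamiltonian flow of $y_i$ on $V^\circ$. It preserves $\mu$. The symplectic map $(y,t,x)\mapsto(y+y_i(x),t,\phi_i^tx)$ identifies
$$\{0<y<\tilde h_i(x),\ 0<t<1\}\tag{8}$$
with the $i$-th slab.

Finally, rescaling (4) gives, for any $\varepsilon>0$, an area-preserving embedding $\zeta\mapsto(y,t)$ of any given closed disc into $(0,\infty)\times(0,1)$ with $y<\pi|\zeta|^2+\varepsilon$. For small $\varepsilon$, its product with the identity embeds $Z(h_i)$ in (8). $\square$

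## 4. Proof of Theorem C

### Step 1. A line bundle and coordinates

Choose a rational $w'\in(0,w)$ such that all $h_i$ are supported in $\{|p|<w'\}$. The class $[\omega]-w'c_1(L)$ is big. Taking a rational class near $(1-\varepsilon)[\omega]$, we find an ample $\mathbb Q$-divisor $D$ such that:

- $D-w'L$ is big;
- $D^n/n!>\sum\int h_i$;
- $[\omega]-[D]$ contains a Kähler form $\eta$.

For sufficiently divisible $d_0$, the bundle $M=\mathcal O(d_0D)$ is very ample, $d_0w'$ is an integer, and $M\otimes L^{-d_0w'}$ has a nonzero section $u$. Put $\Gamma_d=H^0(X,M^d)$.

Take general sections $u_0,\dots,u_m$ of $L$. By Bertini's theorem and adjunction, $C=\{u_1=\dots=u_m=0\}$ is a transversally cut out connected curve of positive genus. Choose an affine open set $X_0$ that meets $C$, avoids $Y$ and the zeros of $u$ and $u_0$, and on which $M$ is trivial. Put $z_i=u_i/u_0$.

Let $S$ be a connected, relatively compact open subset of $C\cap X_0$ of positive genus. A closed submanifold of a Stein manifold is a holomorphic retract of a neighbourhood (Docquier–Grauert). Such a retraction onto $C\cap X_0$, together with $z$, identifies an open subset of $X_0$ with $S\times\mathbb D$, where $\mathbb D\subset\mathbb C^m$ is a small polydisc. We regard elements of $\Gamma_d$ as holomorphic functions $f(y,z)$ on $S\times\mathbb D$.

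### Step 2. Leading exponents

Order $\mathbb Z^m_{\ge0}$ by total degree and then lexicographically. For $t\in\mathbb D$ and $f\ne0$, let $\alpha_t(f)$ be the least $\alpha$ with $\partial_z^\alpha f(\cdot,t)\not\equiv0$ on $S$. Let $e_1,\dots,e_m$ be the standard basis vectors.

**Lemma 4.** *For almost every $t$, all the sets $\alpha_t(\Gamma_d\setminus0)$ are downward closed: if such a set contains $\alpha$ and $\alpha_i>0$, then it contains $\alpha-e_i$.*

*Proof.* For each $d$ and $\alpha$, consider the linear conditions on $f\in\Gamma_d$
$$\partial_z^{\alpha'}f(y,t)=0\qquad(\alpha'<\alpha,\ y\in S).\tag{9}$$
They depend holomorphically on $t$. Their rank is maximal off the zero set of a nonzero holomorphic minor. Off that set, their solutions form a holomorphic vector bundle. Choose $t$ outside these countably many zero sets.

Suppose $\alpha_t(f)=\alpha$ and $\alpha_i>0$. Extend $f$ to a holomorphic family of solutions of (9) for nearby parameters, and let $\dot f\in\Gamma_d$ be its derivative with respect to $t_i$. Differentiating (9) gives
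$$\partial_z^{\alpha'}\dot f(\cdot,t)=-\partial_z^{\alpha'+e_i}f(\cdot,t)\qquad(\alpha'<\alpha).$$
The right side vanishes for $\alpha'<\alpha-e_i$ and is nonzero for $\alpha'=\alpha-e_i$. So $\alpha_t(\dot f)=\alpha-e_i$. $\square$

Replacing $u_i$ by $u_i-t_iu_0$ and shrinking $\mathbb D$, we may assume that $t=0$ has this property. From now on $S$ means $S\times\{0\}$.

### Step 3. The polytopes

Fix $y_0\in S$ and a local coordinate $y$ centred there. If $f$ has leading term $c(y)z^\alpha$, put
$$\operatorname{val}(f)=(\alpha,\operatorname{ord}_{y_0}c)\in\mathbb Z^n.$$
This is additive on products. By Gaussian elimination, $\Gamma_d$ has a basis with distinct values, and these are all the values on $\Gamma_d\setminus0$.

Let $\Pi_d=\frac1d\operatorname{conv}\operatorname{val}(\Gamma_d\setminus0)$. Taking powers shows $\Pi_d\supset\Pi_1$. Since $M$ is very ample, $\Pi_1$ contains $(0,0)$ and $(0,1)$. The sections $u\,u_i^{d_0w'}$ show that it contains $(d_0w'e_i,0)$. Hence all $\Pi_d$ contain a fixed cube.

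It follows that the unit cubes centred at the points of $\operatorname{val}(\Gamma_d\setminus0)$ lie in a translate of $(d+C_0)\Pi_d$, with $C_0$ independent of $d$. Thus
$$(d+C_0)^n\operatorname{vol}\Pi_d\ge\dim\Gamma_d=(dd_0)^nD^n/n!+o(d^n).$$
Fix $d$ so large that $\Pi=\Pi_d/d_0$ has volume greater than $\sum\int h_i$, and put $\kappa=dd_0$.

Let $\Delta_*\subset\mathbb R^m_+$ be the projection of $\Pi$. It contains $0$ and all $w'e_i$. By Lemma 4, it is preserved by setting any coordinates to zero. So an inequality $b\cdot p\le c$ valid on $\Delta_*$ remains valid when the negative entries of $b$ are replaced by $0$. Therefore
$$\Delta_*=\{p\in\mathbb R_+^m:b_\nu\cdot p\le1\ \forall\nu\}$$
for finitely many $b_\nu\in\mathbb R^m_+$. Define $\Delta_*^\circ$ by the strict inequalities $b_\nu\cdot p<1$, as before. It contains $\{|p|<w'\}$.

Let $\ell(p)$ be the length of the fibre of $\Pi$ over $p$. This function is continuous and concave, with $\int\ell=\operatorname{vol}\Pi$. Since $\ell(0)>0$, it is positive on $\Delta_*^\circ$.

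Increase all entries of the $b_\nu$ slightly. This gives an admissible $\Delta\subset\Delta_*^\circ$ such that all $h_i$ are supported in $\Delta^\circ$ and $\int_\Delta\ell>\sum\int h_i$. For small $\varepsilon>0$, the concave function
$$H=\ell-\varepsilon-\sum_i h_i\tag{10}$$
then satisfies the hypotheses of Lemma 2.

### Step 4. The model

Take a basis $f_1,\dots,f_N$ of $\Gamma_d$ with distinct values $(\alpha^j,\beta^j)$ and leading terms $c_j(y)z^{\alpha^j}$. Normalize it so that near $y_0$ we have $c_j=y^{\beta^j}g_j(y)$ with $g_j(0)=1$. Let $S^*$ be $S$ with $y_0$ and the zeros of the $c_j$ removed. It is still connected and of positive genus.

For $\sigma\in(0,1)$, define on $S^*\times\mathbb C^m$
$$E_j=\sigma^{-2\beta^j}|c_j(y)z^{\alpha^j}|^2,\qquad\varphi=\frac1\kappa\log\sum_jE_j,\qquad \rho_j=\frac{E_j}{\sum_lE_l},\qquad p=\frac1\kappa\sum_j\rho_j\alpha^j.$$
Normalize $d^c$ by $d^c\log|z|^2=d\arg z/2\pi$. Write $\eta|_S=da$, which is possible because $S$ is an open surface. Put
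$$\Omega=dd^c\varphi+da.$$
The form $dd^c\varphi$ is semipositive. It is positive on the fibres $\mathbb C^m$, because $0,e_1,\dots,e_m$ occur among the $\alpha^j$ by Lemma 4. Hence $\Omega$ is Kähler. Where all $z_i\ne0$,
$$d^c\varphi=\sum_ip_i\,d\theta_i+\frac1\kappa\sum_j\rho_j\,d^c\log|c_j|^2.\tag{11}$$

The functions $p_i/|z_i|^2$ are smooth, and they are positive because $e_i$ occurs among the exponents. So
$$x_i=z_i\big(p_i/\pi|z_i|^2\big)^{1/2}$$
defines a smooth torus-equivariant map with $\mu(x)=p$. By (11), it is symplectic on each fibre, hence a local diffeomorphism there.

We use the following standard fact [Fu, §4.2]. Given positive constants $C_j$ and affinely spanning vectors $\alpha^j$, the gradient of $\xi\mapsto\log\sum C_je^{\alpha^j\cdot\xi}$ is a bijection onto the interior of their convex hull. Apply this on each stratum $\{z_i\ne0\iff i\in I\}$. It shows that $p$ maps the torus orbits in that stratum bijectively onto the interior of $\Delta_*\cap\mathbb R^I$ in $\mathbb R^I$. These interiors partition $\Delta_*^\circ$.

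Thus $(y,z)\mapsto(y,x)$ is a diffeomorphism onto $S^*\times\mu^{-1}(\Delta_*^\circ)$. By (11), it carries $\Omega$ to $\Omega_A$, where
$$A=a+\frac1\kappa\sum_j\rho_j\,d^c\log|c_j|^2.$$
This connection is toric. It is positive by (6), since $\Omega$ is Kähler.

### Step 5. The area estimate

Put $q=\frac1\kappa\sum\rho_j\beta^j$. On a fixed small punctured disc about $y_0$ we have $\big|\log|g_j|^2\big|\le1$ and
$$A_x=q\,\frac{d\arg y}{2\pi}+O(1),\tag{12}$$
where the remainder is a 1-form bounded independently of $x$ and $\sigma$.

Suppose all $z_i\neq0$. Put $\xi_i=\log|z_i|^2$ and $r=\log(|y|^2/\sigma^2)$, so that
$$\log E_j=\alpha^j\cdot\xi+\beta^jr+\log|g_j|^2.$$
We have
$$\sum_j\rho_j\log E_j=\log\sum_jE_j+\sum_j\rho_j\log\rho_j\ \ge\ \max_j\log E_j-\log N.$$
Every point $(p,q')\in\Pi$ lying over $p$ is a convex combination of the points $(\alpha^j,\beta^j)/\kappa$. It follows that
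$$\kappa(p\cdot\xi+qr)+1\ge\kappa(p\cdot\xi+q'r)-1-\log N.$$
That is, $(q-q')r\ge-C_1$, where $C_1=(2+\log N)/\kappa$.

On the circle $|y|=\sigma^{1/2}$ we have $r=|\log\sigma|$, and we take $q'$ maximal. On the circle $|y|=\sigma^{3/2}$ we have $r=-|\log\sigma|$, and we take $q'$ minimal. Stokes' theorem and (12) give
$$\int_{\sigma^{3/2}\le|y|\le\sigma^{1/2}}dA_x\ \ge\ \ell(\mu(x))-\frac{2C_1}{|\log\sigma|}-O(\sigma^{1/2}),$$
uniformly in $x$. By continuity this also holds when some $x_i=0$.

Fix $\sigma$ so small that the right side exceeds $\ell(\mu(x))-\varepsilon$. Choose a compact connected subsurface $\Sigma\subset S^*$ of positive genus that contains this annulus. By (10) and Proposition 3, there is an embedding
$$\iota:\ Z=\bigsqcup_iZ(h_i)\hookrightarrow(S^*\times\mathbb C^m,\Omega).$$

### Step 6. Transfer to $X$

Choose $\gamma\in\mathbb Z^m_{>0}$ such that, for every $j$, $\alpha>\alpha^j$ implies $\gamma\cdot\alpha>\gamma\cdot\alpha^j$. One may take $\gamma_i=J^m+J^{m-i}$ with an integer $J>\max_j|\alpha^j|$. For $\tau>0$ put
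$$\omega_\tau=\eta+\frac1\kappa\,dd^c\log\sum_j\sigma^{-2\beta^j}\tau^{-2\gamma\cdot\alpha^j}|f_j|^2 .$$
The second term is $1/\kappa$ times the pullback of a Fubini–Study form by the complete linear system of $M^d$. So $\omega_\tau$ is a Kähler form on $X$ in the class $[\omega]$.

Let $\delta_\tau(y,z)=(y,\tau^{\gamma_1}z_1,\dots,\tau^{\gamma_m}z_m)$. For small $\tau$, it maps any given compact subset of $S^*\times\mathbb C^m$ injectively into $S\times\mathbb D\subset X\setminus Y$. By the choice of $\gamma$,
$$\tau^{-\gamma\cdot\alpha^j}f_j\circ\delta_\tau\to c_j(y)z^{\alpha^j}\qquad(\tau\to0)$$
locally uniformly. Also $\delta_\tau^*\eta\to da$. Therefore $\delta_\tau^*\omega_\tau\to\Omega$ in $C^\infty_{\rm loc}$.

Hence $(\delta_\tau\iota)^*\omega_\tau$ converges smoothly to the standard form on fixed star-shaped neighbourhoods of the $Z(h_i)$. The radial primitives of the difference converge to zero. For small $\tau$, the Moser flow is therefore defined near $Z$ up to time one. It corrects $\delta_\tau\iota$ to an embedding of $Z$ in $(X\setminus Y,\omega_\tau)$.

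Finally, join $\omega_\tau$ to $\omega$ by the linear path of Kähler forms, and write $\omega-\omega_\tau=d\vartheta$. The hypersurface $Y$ is symplectic for every form in the path. Choose a smooth family of functions $F$ vanishing on $Y$, with $dF=\vartheta$ on the corresponding symplectic normal bundle of $Y$. The Moser field of $\vartheta-dF$ is tangent to $Y$. Its flow identifies $(X\setminus Y,\omega_\tau)$ with $(X\setminus Y,\omega)$. This proves Theorem C. $\square$

## 5. Coadjoint orbits

**Proof of Theorem A.** The volume condition is necessary. The condition $a_i<w(\lambda)$ follows from (1), since a neighbourhood of $E(a_i,\dots,a_i,b_i)$ contains a ball larger than $B(a_i)$.

For sufficiency, write $X=\mathcal O_\lambda=G_{\mathbb C}/P$. The exclusions force $n\ge3$. Let $I$ be the set of simple roots $\alpha$ with $\langle\lambda,\check\alpha\rangle>0$. The fundamental weights $\varpi_\alpha$, $\alpha\in I$, form a basis of $\operatorname{Pic}X=H^2(X;\mathbb Z)$ and generate the nef cone. The bundle $L=\sum_{\alpha\in I}\varpi_\alpha$ is very ample, and
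$$[\omega_\lambda]=\sum_{\alpha\in I}\langle\lambda,\check\alpha\rangle\varpi_\alpha.$$
So $[\omega_\lambda]-w(\lambda)L$ is nef.

Write $-K_X=\sum c_\alpha\varpi_\alpha$. We claim that $c_\alpha\le n-1$ for all $\alpha\in I$. Let $P_\alpha\supset P$ be the parabolic subgroup obtained by adjoining $\alpha$. The fibre $F_\alpha=P_\alpha/P$ of $X\to G_{\mathbb C}/P_\alpha$ has trivial normal bundle, and its Picard group is generated by $\varpi_\alpha$. So $c_\alpha$ is its Fano index.

By Kobayashi–Ochiai [KO], $c_\alpha\le\dim F_\alpha+1$, with equality only for projective space, and $c_\alpha=\dim F_\alpha$ only for a quadric. If $c_\alpha\ge n$, there are thus two possibilities.

- $F_\alpha=X$, and $X$ is $\mathbb P^n$ or $Q^n$.
- $F_\alpha=\mathbb P^{n-1}$ and $G_{\mathbb C}/P_\alpha=\mathbb P^1$. Then $G_{\mathbb C}$ acts on the base through a simple factor of type $A_1$. Since $X$ is a product of flag manifolds of the simple factors, $X=\mathbb P^1\times\mathbb P^{n-1}$.

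Both are excluded, which proves the claim. Hence $K_X+(n-1)L$ is nef. Theorem C now applies with $w=w(\lambda)$ and $h_i=b_i(1-|p|/a_i)_+$. $\square$

**Proof of Corollary B.** Part 2 is immediate from Theorem A. For part 1, nefness gives $v(\lambda)\ge w(\lambda)^nL^n\ge w(\lambda)^n$, so Theorem A with $k=1$ handles the non-exceptional orbits. The orbits $\mathbb P^n$ and $Q^n$ with $n\ge3$ are rational, so [FLP] applies, as it does to $\mathbb P^1$ and $\mathbb P^2$. The orbit $\mathbb P^1\times\mathbb P^{n-1}$ contains the product of an open disc and an open ball of capacity $w(\lambda)$, and hence every $B(a)$ with $a<w(\lambda)$. $\square$

**Proof of Corollary D.** Necessity follows from volume and Gromov's two-ball theorem in $\mathbb P^n$ [Gr, MP]. For sufficiency, assume $a_1\ge a_2\ge\cdots$ and $k\ge2$. Let $H$ now denote the hyperplane at infinity.

If $a_1<1/2$, apply Theorem C to $\mathbb P^n$ with $L=2H$, $w=1/2$ and $Y=H$. Here $K_X+(n-1)L=(n-3)H$ is nef.

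Otherwise choose $a>a_1$ with $a+a_2<1$ and $a^n+\sum_{i\ge2}a_i^n<1$. Let $X$ be the blow-up of $\mathbb P^n$ at the origin, with exceptional divisor $E$ and its toric Kähler form in the class $H-aE$. The complement of $Y=H\sqcup E$ is symplectomorphic to the shell $\{a<\pi|x|^2<1\}$. The bundle $L=2H-E$ is very ample, and both
$$K_X+(n-1)L=(n-3)H\quad\text{and}\quad H-aE-(1-a)L=(2a-1)(H-E)$$
are nef. Theorem C with $w=1-a$ embeds $B(a_2),\dots,B(a_k)$ in the shell, and $B(a_1)$ fits in the central hole. $\square$

**What remains open.** Quadrics must be excluded from Theorem A. On $Q^n$ with $n\ge3$ and lines of area $1$, there is a unique conic through three general points. Gromov's argument then gives $a_1+a_2+a_3<2$. This rules out three balls of capacity $0.7$, although they satisfy both conditions of Theorem A. So for simple $G$ and $n\ge2$, the list of exceptions is exact. Theorem C with $L=\mathcal O(2)$ shows that on $Q^n$ volume is the only obstruction when all $a_i<1/2$. I have not solved the full packing problem for $Q^n$ or $\mathbb P^1\times\mathbb P^{n-1}$.
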